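# Neumann–Dirichlet eigenvalue inequalities without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rohleder proved that the Neumann and Dirichlet eigenvalues of $-\Delta+V$ satisfy $\mu_{k+r}\le\lambda_k$ if the domain is convex and $V$ is constant in $r$ directions. For all large $k$ we remove both hypotheses and replace $r$ by a shift of the optimal order $k^{1-1/d}$. This holds for every bounded potential on every bounded Lipschitz domain in $\mathbb R^d$, $d\ge2$. An example shows that the restriction to large $k$ is necessary. For constant potentials we obtain a shift $c(e/2)^d$ for all $k$ on arbitrary domains. This proves a conjecture of Filonov, and the Levine–Weinberger conjecture in all dimensions $d\ge34$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded domain for which the embedding $H^1(\Omega)\subset L^2(\Omega)$ is compact. For real $V\in L^\infty(\Omega)$, let $\mu_1(V)\le\mu_2(V)\le\dots$ and $\lambda_1(V)\le\lambda_2(V)\le\dots$ be the Neumann and Dirichlet eigenvalues of $-\Delta+V$.

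### Known results

Rohleder [R1, Theorem 4.2] proved that if $\Omega$ is convex, $V\in W^{1,\infty}(\Omega)$, and $\nabla V$ is orthogonal to a fixed $r$-dimensional subspace, then
$$\mu_{k+r}(V)\le\lambda_k(V)\qquad(k\ge1).\tag{1}$$
He asked to what extent this carries over to non-convex domains. Schmatzler [Sch] obtained related inequalities for variable coefficients under structural conditions.

For $V=0$, the best results I know of are the following.

* On convex domains, $\mu_{k+d}\le\lambda_k$ (Levine–Weinberger [LW]). The *Levine–Weinberger conjecture* is that this holds on all domains.
* On all domains, $\mu_{k+1}<\lambda_k$ (Friedlander [Fr], Filonov [F1]).
* On simply connected planar Lipschitz domains, $\mu_{k+2}<\lambda_k$ (Rohleder [R2, R3]). On all Lipschitz domains, $\mu_3<\lambda_1$ (Tang–Zhang [TZ], Filonov [F3]).
* Filonov [F2] obtained the shift $c(e/2)^d$ for all $k$ on convex domains, and for $k=1,2$ on all domains. He conjectured an exponential shift for all $k$ on all domains [F2, Conjecture 1.5].
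* On Lipschitz domains with $d\ge4$, the shift $\lfloor c_\Omega k^{1-3/d}\rfloor$ is admissible (Safarov–Filonov [SF], Freitas–Gama [FG]). The exponent $1-1/d$ is conjectured; see [FG]. It is known when two-term Weyl asymptotics hold, and these are stable under bounded potentials.

### New results

**Theorem A.** *Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain. There are $c,C>0$, depending only on $\Omega$, such that for every real $V\in L^\infty(\Omega)$,*
$$\mu_{k+\lceil c\,k^{1-1/d}\rceil}(V)<\lambda_k(V)\qquad\text{for all }k\ge C(1+\|V\|_\infty)^{2d}.$$

This is new even for $V=0$. The exponent is optimal. On a cube with $V=0$, the two counting functions differ by a count of lattice points with a zero coordinate, which is $O(\lambda^{(d-1)/2})$.

Let $n_d$ be the largest integer such that $\mu_{k+n_d}(0)<\lambda_k(0)$ for all $k\ge1$ and all bounded domains in $\mathbb R^d$ with compact embedding.

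**Theorem B.**

1. *$n_d\ge c\,(e/2)^d$ for all $d\ge2$, with an absolute constant $c>0$.*
2. *$n_d\ge d$ for all $d\ge34$.*
3. *Let $d\ge5$ and $\gamma=1-\frac1d-\frac4{d+1}>0$. There is $c_d>0$, depending only on $d$, such that $\mu_{k+\lceil c_dk^{\gamma}\rceil}(0)<\lambda_k(0)$ for all $k\ge1$ and all such domains.*

For non-constant potentials, small $k$ must be excluded on general domains, even when $r=d-1$.

**Theorem C.** *For all $d\ge2$ and $K\ge1$ there are a bounded Lipschitz domain in $\mathbb R^d$ and a smooth potential $V$, depending only on $x_d$, such that $\mu_{k+1}(V)>\lambda_k(V)$ for $k=1,\dots,K$.*

The following statements for Schrödinger operators hold for every $k\ge1$.

**Corollary D.**

1. *Under Rohleder's hypotheses, $r$ in (1) can be replaced by $\max\{r,\lfloor c'k^{1-1/d}\rfloor\}$, where $c'=c'(\Omega,\|V\|_\infty)>0$.*
2. *Let $\Omega=\Omega_1\times\Omega_2$ with bounded Lipschitz factors, $\Omega_1\subset\mathbb R^r$ and $r\ge2$. If $V\in L^\infty$ is independent of the first $r$ variables, then $\mu_{k+n_r}(V)<\lambda_k(V)$.*
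3. *For every bounded Lipschitz $\Omega$ there is $\varepsilon>0$, independent of $k$, such that $\mu_{k+n_d}(V)<\lambda_k(V)$ whenever $\|V\|_\infty<\varepsilon$.*

I do not prove the Levine–Weinberger conjecture for $d\le33$. Nor do I prove the conjecture in [FG] that, for $V=0$, the exponent $1-1/d$ holds with a domain-independent constant.

Plane waves were used as test functions in [Fr, F1], and their linear combinations in [SF, F2]. Here we use that the energy form on all superpositions of plane waves has trace zero, and we bound its trace norm from below.

## 2. Plane waves

Put $q_\lambda[u]=\int_\Omega\big(|\nabla u|^2+(V-\lambda)|u|^2\big)$. The next lemma is the argument of [F1, SF].

**Lemma 1.** *Let $\lambda=\lambda_k(V)$. Let $W\subset H^1(\Omega)$ be an $n$-dimensional space of weak solutions of $(-\Delta+V)w=\lambda w$, with $q_\lambda<0$ on $W\setminus\{0\}$. Then $\mu_{k+n}(V)<\lambda_k(V)$.*

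*Proof.* Let $L$ be the span of the first $k$ Dirichlet eigenfunctions. Since $W$ is $q_\lambda$-orthogonal to $H_0^1(\Omega)$, we have $L\cap W=\{0\}$ and $q_\lambda[\phi+w]=q_\lambda[\phi]+q_\lambda[w]\le0$ on $L\oplus W$.

Suppose $\mu_{k+n}\ge\lambda$. Choose $0\ne u=\phi+w\in L\oplus W$ orthogonal to the first $k+n-1$ Neumann eigenfunctions. Then $q_\lambda[u]\ge0$. Hence $w=0$, and $u\in H_0^1(\Omega)$ is a Neumann eigenfunction. Extending $u$ and $V$ by zero gives a compactly supported solution on $\mathbb R^d$, contrary to unique continuation. ∎

Let $\sigma$ be the uniform probability measure on $\mathbb S=\mathbb S^{d-1}$, let $\chi=\mathbf 1_\Omega$, and let $\hat f(\zeta)=\int e^{-ix\cdot\zeta}f(x)\,dx$. For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the trace and Hilbert–Schmidt norms.

For $\kappa\ge1$ put $N=\kappa^{d-1}$ and define, on $L^2(\mathbb S,\sigma)$,
$$Eg(x)=N^{1/2}\int_{\mathbb S}e^{i\kappa x\cdot\xi}g(\xi)\,d\sigma(\xi),\qquad T=(\chi E)^*(\chi E),\qquad A=\kappa\Big(T-\sum_{j=1}^d\xi_jT\xi_j\Big).$$
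The function $h=Eg$ solves $-\Delta h=\kappa^2h$, and
$$\langle Ag,g\rangle=\kappa^{-1}\int_\Omega\big(\kappa^2|h|^2-|\nabla h|^2\big).\tag{2}$$
Since $\chi E$ is Hilbert–Schmidt, $T$ and $A$ are trace class. Since $\sum\xi_j^2=1$, we have $\operatorname{tr}A=0$. Thus the positive part $A_+$ satisfies
$$\operatorname{tr}A_+=\tfrac12\|A\|_1.\tag{3}$$

## 3. Proof of Theorem A

Constants in this section may depend on $\Omega$, but not on $\kappa$ or $V$. Let $\nu$ be the outer unit normal. Define operators into $L^2(\partial\Omega)$ by
$$\Theta g=(Eg)|_{\partial\Omega},\qquad Dg=\kappa^{-1}\partial_\nu Eg=i\sum_j\nu_j\Theta(\xi_jg).$$
Green's formula gives $A=-\Theta^*D$. Both $\|\Theta\|_2^2$ and $\|D\|_2^2$ are at most $|\partial\Omega|N$.

### 3.1. Flat pieces of the boundary

Call a measurable set $F\subset\partial\Omega$ *$\delta$-flat with direction* $\mathbf e\in\mathbb S$ if $\partial\Omega$ is differentiable at each point of $F$ and
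$$|(x-y)\cdot\mathbf e|\le\delta|x-y|,\qquad|\nu(x)-\mathbf e|\le\delta\qquad(x,y\in F).$$

For each $\delta>0$, finitely many disjoint $\delta$-flat sets cover $\partial\Omega$ up to measure $\delta$. Indeed, consider the points $x$ of differentiability such that $|(y-x)\cdot\nu(x)|\le\frac\delta2|y-x|$ for all $y\in\partial\Omega\cap B_{1/l}(x)$. By Rademacher's theorem these sets increase to full measure as $l\to\infty$. Take $l$ large, and cut the set into pieces of diameter less than $1/l$ on which $\nu$ varies by at most $\delta/2$.

**Lemma 2.** *Let $F$ be $\delta$-flat with direction $\mathbf e$, and let $a\in C^\infty(\mathbb S)$ vanish where $|\xi\cdot\mathbf e|<2\delta$. Then $\sup_{\kappa\ge1}\|\mathbf 1_F\Theta a\|<\infty$.*

*Proof.* The operator $(\mathbf 1_F\Theta a)(\mathbf 1_F\Theta a)^*$ has kernel $N\int e^{i\kappa(x-y)\cdot\xi}|a|^2d\sigma$ on $F\times F$. The stationary points $\pm(x-y)/|x-y|$ lie at distance at least $\delta$ from $\operatorname{supp}a$. Integration by parts therefore bounds the kernel by $CN(1+\kappa|x-y|)^{-d}$. Since $|\partial\Omega\cap B_s(x)|\le Cs^{d-1}$, Schur's test gives the claim. ∎

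### 3.2. The positive eigenvalues of $A$

Let $\alpha_1\ge\alpha_2\ge\dots\ge0$ be the eigenvalues of $A_+$.

**Lemma 3.** *There are $c_0,C_1>0$ such that, for all large $\kappa$:*

* (a) *$\sum_{j\le n}\alpha_j\le C_\varepsilon n+\varepsilon N$ for all $n$ and all $\varepsilon>0$;*
* (b) *$\sum_{j>C_1N}\alpha_j\le1$;*
* (c) *$\sum_j\alpha_j\ge c_0N$.*

*Proof.* (a) Take disjoint $\delta$-flat sets $F_l$ with directions $\mathbf e_l$ as in §3.1. Choose smooth $0\le a_l\le1$ equal to $0$ for $|\xi\cdot\mathbf e_l|<2\delta$ and to $1$ for $|\xi\cdot\mathbf e_l|>3\delta$.

By Lemma 2, $\Theta'=\sum_l\mathbf 1_{F_l}\Theta a_l$ has norm at most $C_\delta$. The kernel of $\Theta-\Theta'$ is bounded by $N^{1/2}$ and vanishes outside a set of measure $O(\delta)$. Hence $\|\Theta-\Theta'\|_2^2\le C\delta N$.

Replacing $\Theta$ by $\Theta'$ in $A=-i\sum_j\Theta^*\nu_j\Theta\xi_j$ gives $A=A'+A''$ with $\|A'\|\le dC_\delta^2$ and $\|A''\|_1\le C\sqrt\delta\,N$. The sum in (a) equals $\operatorname{tr}(PA)$ for an orthogonal projection $P$ of rank at most $n$. Taking $\delta$ small proves (a).

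(b) Let $\overline\Omega\subset B_R(0)$ and $l=\lceil2eR\kappa\rceil$. Replace $e^{i\kappa x\cdot\xi}$ in the kernel of $\Theta$ by its Taylor polynomial of degree $l-1$. The error is at most $(\kappa R)^l/l!\le2^{-l}$. Polynomials of degree less than $l$, restricted to $\mathbb S$, form a space of dimension $O(l^{d-1})$.

Thus $A=-\Theta^*D$ is within $CN2^{-l}$ in trace norm of an operator of rank at most $C_1N$. Since $\alpha_j$ is at most the $j$-th singular value of $A$, (b) follows.

(c) Fix orthonormal vectors $\mathbf e,\mathbf e'$ and put $\xi_\pm=(\mathbf e'\pm\mathbf e)/\sqrt2$. Choose smooth $a_\pm\ge0$ supported in $\{|\xi-\xi_\pm|<1/10\}$, with $a_\pm(\xi_\pm)>0$. Define
$$\Phi(y)=\iint e^{iy\cdot(\xi-\eta)}(1-\xi\cdot\eta)\,a_+(\xi)a_-(\eta)\,d\sigma(\xi)\,d\sigma(\eta).$$
The map $(\xi,\eta)\mapsto\xi-\eta$ is a submersion where $\xi\ne\pm\eta$. Hence $\Phi(y)=\int e^{iy\cdot\zeta}b(\zeta)\,d\zeta$, where $0\le b\in C_c^\infty(\{\zeta\cdot\mathbf e>1\})$ and $b(\sqrt2\,\mathbf e)>0$. In particular, $\Phi$ is a Schwartz function.

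The function $I(\omega)=\int_{y\cdot\omega<0}\Phi(y)\,dy$ is continuous on $\mathbb S$. Fourier inversion gives
$$I(\mathbf e)=(2\pi)^{d-1}\int_0^\infty\frac{b(s\mathbf e)}{is}\,ds\ne0.$$
Choose $\delta\in(0,1/4)$ such that $I(\omega)\ne0$ for $|\omega-\mathbf e|\le\delta$. Take a $\delta$-flat set $F$ of positive measure. After rotating $\Omega$, we may assume that its direction is $\mathbf e$.

For $x\in F$ put $g_x^\pm(\xi)=N^{1/2}e^{-i\kappa x\cdot\xi}a_\pm(\xi)$. Lemma 2 says that $\int_F|\langle g,g_x^\pm\rangle|^2dS(x)\le C\|g\|^2$ for all $g$. Expanding $A$ in eigenvectors and using Cauchy–Schwarz gives
$$\int_F|\langle Ag_x^+,g_x^-\rangle|\,dS(x)\le C\|A\|_1.$$
On the other hand, the definition of $A$ and differentiability of $\partial\Omega$ at $x$ give
$$N^{-1}\langle Ag_x^+,g_x^-\rangle=\int_{\kappa(\Omega-x)}\Phi(y)\,dy\longrightarrow I(\nu(x))\ne0\qquad(\kappa\to\infty).$$
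By Fatou's lemma, $\liminf_{\kappa\to\infty}\|A\|_1/N>0$. Now (3) proves (c). ∎

**Lemma 4.** *There are $c_2,c_3>0$ such that, for all large $\kappa$, some subspace $G\subset L^2(\mathbb S)$ of finite dimension at least $c_2N$ satisfies*
$$\langle Ag,g\rangle\ge c_3\|g\|^2,\qquad\|Dg\|\le C\|g\|\qquad(g\in G).$$

*Proof.* Lemma 3 gives $c_0N\le C_\varepsilon n+\varepsilon N+C_1N\alpha_n+1$ for every $n$. Take $\varepsilon=c_0/4$, $c_2=c_0/(16C_\varepsilon)$ and $n=2\lceil c_2N\rceil$. For large $\kappa$ we obtain $\alpha_n\ge c_3:=c_0/(4C_1)$.

Since $\|D\|_2^2\le CN$, the $(n/2+1)$-st singular value of $D$ is bounded by a constant. Hence $\|Dg\|\le C\|g\|$ on a subspace of codimension $n/2$. Intersect it with the span of the first $n$ eigenvectors of $A_+$. ∎

### 3.3. Adding the potential

We use two standard bounds for $\kappa\ge1$:
$$\|Eg\|_{L^2(\Omega)}\le C\|g\|,\qquad\kappa\|\mathcal Rf\|_{L^2(\Omega)}+\|\nabla\mathcal Rf\|_{L^2(\Omega)}\le C\|f\|_{L^2(\Omega)}.\tag{4}$$
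Here $\mathcal R=(-\Delta-\kappa^2-i0)^{-1}$ is the free outgoing resolvent, and $f$ is extended by zero. For the first bound, split $g$ into pieces supported in $\{\pm\xi_j\ge d^{-1/2}\}$ and apply Plancherel's theorem on the hyperplanes $x_j=\text{const}$. The second is the high-energy resolvent estimate [Ag, Appendix A].

Let $M=1+\|V\|_\infty$ and $\kappa\ge C_2M^2$, with $C_2$ large. Then $\|\mathcal RV\|\le1/2$ on $L^2(\Omega)$. For $g\in G$ set
$$u=(1+\mathcal RV)^{-1}Eg=Eg+w,\qquad w=-\mathcal RVu.$$
Then $u\in H^1(\Omega)$ and $(-\Delta+V)u=\kappa^2u$.

Let $\|g\|=1$. By (4), $\|u\|\le C$ and $\kappa\|w\|+\|\nabla w\|\le CM$. The trace inequality gives
$$\|w\|^2_{L^2(\partial\Omega)}\le C\|w\|\,\|w\|_{H^1}\le CM^2/\kappa.$$
By (2), Green's formula and Lemma 4,
$$\begin{aligned}
q_{\kappa^2}[u]&=-\kappa\langle Ag,g\rangle+2\kappa\operatorname{Re}\int_{\partial\Omega}(Dg)\,\overline w+\int_\Omega\big(|\nabla w|^2-\kappa^2|w|^2+V|u|^2\big)\\
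&\le-c_3\kappa+CM\sqrt\kappa+CM^2<0,
\end{aligned}$$
provided $C_2$ is large enough. In particular, the linear map $g\mapsto u$ is injective on $G$.

Finally, Weyl's law gives $\lambda_k(V)\ge c_4k^{2/d}-M$. If $k\ge CM^{2d}$ with $C$ large, then $\kappa=\lambda_k(V)^{1/2}$ satisfies $\kappa\ge C_2M^2$ and $c_2N\ge ck^{1-1/d}$. Lemma 1 completes the proof. ∎

## 4. Proof of Theorem B

Let $V=0$. Rescale $\Omega$ so that $\lambda_k=1$, and take $\kappa=1$. The kernels of $T$ and $A$ are
$$T(\xi,\eta)=\hat\chi(\xi-\eta),\qquad A(\xi,\eta)=\tfrac12|\xi-\eta|^2\hat\chi(\xi-\eta).$$
Let $n$ be the number of positive eigenvalues of $A$. By (2) and Lemma 1, $n$ is finite and $\mu_{k+n}<\lambda_k$. Since $A\ne0$ and $A\le T$, (3) gives
$$n\ge1,\qquad\tfrac12\|A\|_1=\operatorname{tr}A_+\le n\|T\|.\tag{5}$$

In §§4.1–4.4 we assume $d\ge34$. Write $x=(y,z)\in\mathbb R^3\times\mathbb R^{d-3}$, and let $p_s(y)=(4\pi s)^{-3/2}e^{-|y|^2/(4s)}$. Set
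$$t=\frac{d-3}2,\qquad\rho(y)=\big|\{z:(y,z)\in\Omega\}\big|,\qquad m=\|p_t*\rho\|_\infty.$$
We compare both norms in (5) with $m$. Let $\omega_l$ be the volume of the unit ball in $\mathbb R^l$, and let $j_*$ be the first positive zero of the Bessel function $J_{(d-5)/2}$.

### 4.1. A lower bound for $m$

**Lemma 5.** *$m\ge\rho_*:=\omega_{d-3}\,j_*^{\,d-3}$.*

*Proof.* For $\varepsilon>0$, the function $U=\log((\rho+\varepsilon)/\rho_*)$ is bounded on $\mathbb R^3$. By the Faber–Krahn inequality, a nonempty slice over $y$ has first Dirichlet eigenvalue at least
$$(\rho_*/\rho(y))^{1/t}\ge e^{-U(y)/t}\ge1-U(y)/t.$$
Therefore
$$\int|\nabla u|^2\ge\int\big(|\nabla_yu|^2+(1-U/t)|u|^2\big)\qquad(u\in C_c^\infty(\Omega)).$$
Since $\lambda_1\le1$, this forces $\inf\operatorname{spec}(-t\Delta-U)\le0$ on $L^2(\mathbb R^3)$.

Segal's lemma [RS, §X.9] gives $\|e^{(t\Delta+U)/2}\|\le\|e^{t\Delta/2}e^{U/2}\|$. Square this, and apply Schur's test with test function $e^{U/2}$:
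$$1\le\|e^{t\Delta+U}\|\le\|e^{U/2}e^{t\Delta}e^{U/2}\|\le\|p_t*e^U\|_\infty=\frac{m+\varepsilon}{\rho_*}.$$
Let $\varepsilon\to0$. ∎

### 4.2. A lower bound for the trace norm

**Lemma 6.** *$\|A\|_1\ge\pi^{3/2}t^{1/2}e^{-\pi^2/(3t)}\,m\ge16\,m$.*

*Proof.* Let $\mathbf e\in\mathbb R^3\times\{0\}$ be a unit vector, and write $\xi^*=\xi-2(\xi\cdot\mathbf e)\mathbf e$. For measurable $b$ with $|b|\le1$, the operator $(Bg)(\xi)=b(\xi)g(\xi^*)$ is a contraction. Moreover,
$$\operatorname{tr}(BA)=\int b(\xi)A(\xi^*,\xi)\,d\sigma(\xi).$$
This follows from the trace-norm convergent representation $T=\int_\Omega\langle\cdot,v_x\rangle v_x\,dx$, where $v_x(\xi)=e^{-ix\cdot\xi}$.

The variable $s=\xi\cdot\mathbf e$ has density $c_*(1-s^2)^t$ on $[-1,1]$. Since $1-s^2\le e^{-s^2}$, we have $c_*\ge\sqrt{t/\pi}$. Choosing $b$ to cancel the phase of $A(\xi^*,\xi)$ gives
$$\|A\|_1\ge c_*\int_{-1}^12s^2\,|\hat\rho(2s\mathbf e)|\,(1-s^2)^t\,ds.$$
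Average over $\mathbf e\in\mathbb S^2$, and use $1-s/4\ge e^{-s}$ for $0\le s\le3$:
$$\|A\|_1\ge\frac{c_*}{8\pi}\int_{|\zeta|<2}|\hat\rho(\zeta)|\Big(1-\frac{|\zeta|^2}4\Big)^td\zeta\ge\frac{c_*}{8\pi}\int_{|\zeta|^2\le3}|\hat\rho(\zeta)|\,e^{-t|\zeta|^2}d\zeta.\tag{6}$$

Take the normalized Dirichlet ground state of $B_{\sqrt3/2}(0)\subset\mathbb R^3$, and let $\varphi$ be the squared modulus of its unitary Fourier transform. Then $\varphi$ is an even probability density, $\hat\varphi$ is supported in $\{|\zeta|^2\le3\}$, and $\int|y|^2\varphi=4\pi^2/3$. Fourier inversion and (6) give
$$\|A\|_1\ge\pi^2c_*\,\|\rho*p_t*\varphi\|_\infty.$$
By Jensen's inequality,
$$(p_t*\varphi)(y)=p_t(y)\int e^{(2y\cdot w-|w|^2)/(4t)}\varphi(w)\,dw\ge e^{-\pi^2/(3t)}p_t(y).$$
As $\rho\ge0$, the first inequality of the lemma follows. Its constant increases with $t$ and exceeds $17$ at $t=31/2$. ∎

### 4.3. An upper bound for $\|T\|$

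**Lemma 7.** *$\|T\|\le X_d\,\rho_*+Y_d\,m$, where*
$$X_d=\frac{4\pi d(\sqrt d+1)\,(d-2)!}{j_*^{\,d-3}},\qquad Y_d=207\,d^4(2e)^{-d/2}.$$

*Proof.* The number $\|T\|$ is the norm on $L^2(\Omega)$ of convolution with
$$H(x)=\int e^{ix\cdot\xi}d\sigma(\xi)=2^\beta\,\Gamma(d/2)\,|x|^{-\beta}J_\beta(|x|),\qquad\beta=\frac d2-1.$$
Write $H=\sum_jH_j$ with $H_j=-\partial_j^2H$, and put $R=2d$. In the spirit of Tomas [To], split $H$ into the near part $\sum_jH_j\mathbf 1_{|x_j|\le R}$ and the remaining far part.

*Near part.* View $\mathbb S$ as two graphs over $\{\xi_j=0\}$, and put $\tau_j=(1-|\xi|^2+\xi_j^2)_+^{1/2}$ for $\xi\in\mathbb R^d$. The Fourier transform of $H_j\mathbf 1_{|x_j|\le R}$ is then
$$\frac{2(2\pi)^{d-1}}{d\,\omega_d}\,M_j(\xi),\qquad M_j=\tau_j\int_{-R}^R\cos(\tau_js)\cos(\xi_js)\,ds=\tau_j\sum_\pm\frac{\sin R(\tau_j\pm|\xi_j|)}{\tau_j\pm|\xi_j|}.$$
Since $\tau_j\le\min(\tau_j,|\xi_j|)+\big|\tau_j-|\xi_j|\big|$, we have $|M_j|\le R\min(\tau_j,|\xi_j|)+2$.

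Considering $|\xi|\le1$ and $|\xi|>1$ separately shows that $\min(\tau_j,|\xi_j|)\le|\xi_j|/|\xi|$. Hence $\sum_j|M_j|\le R\sqrt d+2d$. The near part therefore has norm at most
$$\frac{4(2\pi)^{d-1}(\sqrt d+1)}{\omega_d}=X_d\,\rho_*.$$
The equality uses $\omega_d\,\omega_{d-3}=(2\pi)^{d-1}/\big(\pi d\,(d-2)!\big)$.

*Far part.* With $s=|x|$,
$$H_j(x)=2^\beta\,\Gamma(d/2)\big(s^{-\beta-1}J_{\beta+1}(s)-x_j^2s^{-\beta-2}J_{\beta+2}(s)\big).$$
Bessel functions of nonnegative order are bounded by $1$. So the far part is bounded in modulus by $\frac32\,2^\beta\,\Gamma(d/2)\,s^{-\beta}\mathbf 1_{s>R}$.

For $s\ge R$ we have $s^2/6\ge t$, and hence $\|p_{s^2/6}*\rho\|_\infty\le m$. On $\{|y|\le s\}$ we also have $p_{s^2/6}\ge(2\pi e/3)^{-3/2}s^{-3}\ge1/(14s^3)$. Consequently
$$|\Omega\cap B_s(x)|\le14\,m\,s^3\qquad(x\in\mathbb R^d,\ s\ge R).$$
By Schur's test, the norm of the far part on $L^2(\Omega)$ is at most
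$$\tfrac32\,2^\beta\,\Gamma(d/2)\int_R^\infty\beta s^{-\beta-1}\cdot14\,m\,s^3\,ds=168\,\frac{d-2}{d-8}\,\Gamma(d/2)\,d^{4-d/2}\,m\le Y_d\,m.$$
The last step uses $d\ge34$ and $\Gamma(x)\le(x/e)^x$ for $x\ge7$. ∎

### 4.4. Proof of parts 1 and 2

By (5) and Lemmas 5–7,
$$n\ge\frac8{X_d+Y_d}\qquad(d\ge34).\tag{7}$$
Qu and Wong [QW] proved that the first positive zero of $J_a$ exceeds $a+1.85\,a^{1/3}$ for $a>0$. Together with Stirling's formula, this gives
$$X_d\le Cd^3(2/e)^d\exp(-c\,d^{1/3})$$
with absolute constants. Also $Y_d=o((2/e)^d)$. Thus $n\ge(e/2)^d$ for all large $d$. Since $n\ge1$ in every dimension, part 1 follows.

For $d\ge34$, the Qu–Wong bound gives $j_*\ge(d+4)/2$. Therefore
$$dX_d\le a_d:=4\pi d^2(\sqrt d+1)\,(d-2)!\,\Big(\frac2{d+4}\Big)^{d-3}.$$
Since $19^{31}>4.3\cdot10^{39}$ and $32!<2.7\cdot10^{35}$, we have $a_{34}<7$. For $d\ge34$,
$$\frac{a_{d+1}}{a_d}\le2\Big(1+\frac1d\Big)^{5/2}\Big(1-\frac1{d+5}\Big)^{d-3}\le2\Big(\frac{35}{34}\Big)^{5/2}e^{-31/39}<1.$$
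The sequence $dY_d$ also decreases for $d\ge34$, and $34\,Y_{34}<0.01$. Hence $d(X_d+Y_d)<8$, and (7) gives $n>d$. This proves part 2.

### 4.5. Proof of part 3

Now let $d\ge5$, with constants depending only on $d$. Tile $\mathbb R^d$ by unit cubes $Q$, and put
$$\theta_Q=|\Omega\cap Q|,\qquad Z=\sum_Q\theta_Q^{\,2d/(d-1)}.$$

*Step 1: $Z\ge ck$.* Suppose that fewer than $k$ cubes have $\theta_Q\ge1/2$. Then some nonzero combination $u$ of the first $k$ Dirichlet eigenfunctions, extended by zero, has mean zero on each of them. On every other cube, $|\int_Qu|^2\le\frac12\int_Q|u|^2$. The Poincaré inequality on each cube gives $\|\nabla u\|^2\ge\frac{\pi^2}2\|u\|^2$. This contradicts $\lambda_k=1$.

*Step 2: $\operatorname{tr}(AT)\ge cZ^{1-1/d}$.* Fix a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-1,1]^d$ and $\operatorname{supp}\hat\psi\subset B_1(0)$. Then $\chi*\psi\ge\theta_Q$ on $Q$.

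Under $\sigma\otimes\sigma$, the variable $\zeta=\xi-\eta$ has density proportional to $|\zeta|^{-1}(4-|\zeta|^2)_+^{(d-3)/2}$. The Sobolev embedding $\dot H^{1/2}\subset L^{2d/(d-1)}$ gives
$$\operatorname{tr}(AT)=\tfrac12\iint|\xi-\eta|^2|\hat\chi(\xi-\eta)|^2d\sigma\,d\sigma\ge c\int_{|\zeta|<1}|\zeta|\,|\hat\chi|^2d\zeta\ge c\|\chi*\psi\|^2_{L^{2d/(d-1)}}\ge cZ^{1-1/d}.$$

*Step 3: $\|T\|\le CZ^{2/(d+1)}$.* The Stein–Tomas theorem [St, Chapter IX] states that $\|Eg\|_{L^p(\mathbb R^d)}\le C\|g\|$ for $p=2(d+1)/(d-1)$. Since $Eg$ equals its convolution with a fixed Schwartz function, it follows that $\sum_Q\sup_Q|Eg|^p\le C\|g\|^p$. By Hölder's inequality,
$$\int_\Omega|Eg|^2\le\sum_Q\theta_Q\sup_Q|Eg|^2\le C\Big(\sum_Q\theta_Q^{(d+1)/2}\Big)^{2/(d+1)}\|g\|^2.$$
The last sum is at most $Z$, because $\theta_Q\le1$ and $(d+1)/2\ge2d/(d-1)$.

By (5), $\operatorname{tr}(AT)\le\|T\|\operatorname{tr}A_+\le n\|T\|^2$. The three steps now give $n\ge cZ^\gamma\ge c_dk^\gamma$. ∎

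## 5. Proof of Theorem C

Write $x=(y,z)\in\mathbb R^{d-1}\times\mathbb R$. Let $B=\prod_i(-l_i,l_i)\subset\mathbb R^{d-1}$, with the numbers $l_i^{-2}$ rationally independent. Its Dirichlet eigenvalues $\Lambda_1<\Lambda_2<\dots$ are then simple.

Fix an even $F_0\in C_c^\infty(-\frac12,\frac12)$ that is nonincreasing on $[0,\infty)$, with $F_0(0)=1$. For small $\varepsilon>0$ put
$$F=F_0+\varepsilon^2,\qquad f(z)=F(z/\varepsilon),\qquad V=f''/f,$$
$$\Omega=\{(y,z):|z|<\varepsilon,\ y\in(1+\sqrt\varepsilon\,|z|)B\}.$$
This domain is star-shaped with respect to a ball, so it is Lipschitz. It suffices to show that, for each $k$,
$$\limsup_{\varepsilon\to0}\lambda_k(V)\le\Lambda_k,\qquad\liminf_{\varepsilon\to0}\mu_{k+1}(V)\ge\Lambda_{k+1}.\tag{8}$$
For $u=fv$, integration by parts gives
$$\int_\Omega\big(|\nabla u|^2+V|u|^2\big)=\int_\Omega f^2|\nabla v|^2+\int_{\partial\Omega}ff'\,\nu_z\,|v|^2.\tag{9}$$

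*Dirichlet bound.* Take $v=\phi(y)\eta(z/\varepsilon)$, where $\phi\in H_0^1(B)$ and $\eta\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. Since $F=\varepsilon^2$ wherever $\eta'\ne0$, (9) gives $\lambda_k(V)\le\Lambda_k+O(\varepsilon^2)$.

*Neumann bound.* The boundary weight in (9) vanishes at $z=\pm\varepsilon$. On the lateral boundary it is at least $c\sqrt\varepsilon\,f|f'|$, because the domain widens as $|z|$ grows.

Map $\Omega$ to a cylinder by $y\mapsto y/(1+\sqrt\varepsilon|z|)$. This change of variables has differential $I+O(\sqrt\varepsilon)$. Then put $z=\varepsilon s$. The Rayleigh quotient of $u$ is at least $(1-C\sqrt\varepsilon)\,\mathfrak b[v]/\|v\|_F^2$, where
$$\|v\|_F^2=\int_{B\times(-1,1)}F^2|v|^2,\qquad\mathfrak b[v]=\|\nabla_yv\|_F^2+\varepsilon^{-2}\|\partial_sv\|_F^2+\frac c{\sqrt\varepsilon}\int_{\partial B\times(-1,1)}F|F'|\,|v|^2.$$

Let $\tau=\int_{-1}^1F^2$, $v_0(y)=\tau^{-1}\int_{-1}^1F^2v\,ds$ and $w=v-v_0$. Since $F$ is nonincreasing in $|s|$, Cauchy–Schwarz gives
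$$\int_{-1}^1F^2|w|^2ds\le\int_{-1}^1F^2|v(y,s)-v(y,0)|^2ds\le\int_{-1}^1F^2|\partial_sv|^2ds.$$
Thus $\|w\|_F^2\le\varepsilon^2\mathfrak b[v]$. By orthogonality, $\|\nabla_yv_0\|_F^2+\|\nabla_yw\|_F^2\le\mathfrak b[v]$. The trace inequality on $B$ then gives
$$\int_{\partial B\times(-1,1)}F^2|w|^2\le C\big(\varepsilon\|\nabla_yw\|_F^2+\varepsilon^{-1}\|w\|_F^2\big)\le C\varepsilon\,\mathfrak b[v].$$

Fix an interval $I_0$ on which $F_0$ and $|F_0'|$ are bounded away from zero. Integrating $|v_0|^2\le2|v|^2+2|w|^2$ over $\partial B\times I_0$ yields $\int_{\partial B}|v_0|^2\le C\sqrt\varepsilon\,\mathfrak b[v]$. Hence
$$\tau\Big(\int_B|\nabla v_0|^2+\varepsilon^{-1/4}\int_{\partial B}|v_0|^2\Big)\le(1+C\varepsilon^{1/4})\,\mathfrak b[v].$$

Let $\Lambda_j^\varepsilon$ be the Robin eigenvalues of $B$ with parameter $\varepsilon^{-1/4}$. By separation of variables, $\Lambda_j^\varepsilon\to\Lambda_j$. Impose the $k$ linear conditions that $v_0$ be orthogonal to the first $k$ Robin eigenfunctions. Then
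$$\|v\|_F^2=\tau\int_B|v_0|^2+\|w\|_F^2\le\Big(\frac{1+C\varepsilon^{1/4}}{\Lambda^\varepsilon_{k+1}}+\varepsilon^2\Big)\mathfrak b[v].$$
The max–min principle gives the second inequality in (8). ∎

## 6. Proof of Corollary D

1. Choose $c'\le c$ so small that $\lfloor c'k^{1-1/d}\rfloor=0$ below the threshold of Theorem A. Combine Theorem A with (1).

2. By separation of variables, the eigenvalues are the sums $\lambda_i^{(1)}+\lambda_l^{(2)}$ and $\mu_i^{(1)}+\mu_l^{(2)}$, where the first factor carries no potential. Let $k_l=\#\{i:\lambda_i^{(1)}+\lambda_l^{(2)}\le\lambda_k(V)\}$, so that $\sum_lk_l\ge k$. If $k_l\ge1$, then $\mu_i^{(1)}+\mu_l^{(2)}<\lambda_k(V)$ for all $i\le k_l+n_r$. Sum over these $l$.

3. For $\|V\|_\infty\le1$, Theorem A covers all $k\ge k_0(\Omega)$. For the finitely many remaining $k$, the strict inequalities at $V=0$ persist for small $V$, since each eigenvalue moves by at most $\|V\|_\infty$. ∎
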